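\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Hs}{\mathrm{H}}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\title[Hypoellipticity and embedding of $CR$ manifolds]
{Hypoellipticity in degree one and embedding of Levi degenerate $CR$ manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 32V30. Secondary: 32V20, 32V25, 32W10, 35H10}
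\keywords{$CR$-embedding, maximal hypoellipticity, higher order pseudoconcavity, finite type, Carleman estimate}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
We prove that a smooth abstract $CR$ manifold, of any codimension, is locally embeddable wherever its Kohn Laplacian is maximally hypoelliptic on $(0,1)$-forms. The Levi form may vanish to any finite order. The proof yields embeddings, holomorphic extension and the Poincar\'e lemma under a higher order pseudoconcavity condition. It also shows that pseudoconvex $CR$ manifolds of dimension five and of finite type are locally embeddable.
\end{abstract}

\section{Introduction}
Throughout, $M$ is a smooth abstract $CR$ manifold of $CR$ dimension $m\ge1$ and $CR$ codimension $d\ge1$, and $n=m+d$. We call $M$ \emph{locally embeddable} at $p_0$ if $n$ smooth $CR$ functions with $\C$-independent differentials exist near $p_0$. We write $HM$ for the bundle of real parts of vectors in $T^{0,1}M$, and $H^0M\subset T^*M$ for its annihilator. The manifold is \emph{bracket generating} at $p_0$ if the iterated commutators of sections of $HM$ span $T_{p_0}M$.

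Let $Z_1,\dots,Z_m$ be a local frame of $T^{0,1}M$, and fix a Hermitian metric and a smooth density. We say that $M$ is \emph{maximally hypoelliptic in degree one} at $p_0$ if it is bracket generating at $p_0$ and
\begin{equation}\label{max}
\sum_j\big(\|Z_ju\|^2+\|\bar Z_ju\|^2\big)\le C\big(\|\db_Mu\|^2+\|\db_M^*u\|^2+\|u\|^2\big)
\end{equation}
for all smooth $(0,1)$-forms $u$ supported in some neighborhood of $p_0$. Our main result is the following.

\begin{thm}\label{main}
If $M$ is maximally hypoelliptic in degree one at $p_0$, then $M$ is locally embeddable at $p_0$.
\end{thm}

Kohn's condition $Y(1)$ is the special case in which no nonzero characteristic covector has vanishing Levi form. Our concern is the degenerate case, where commutators of arbitrary length are needed.

Theorem~\ref{main} rests on a geometric statement. For $\xi\in H^0M$, let $\cL_\xi(Z)=i\xi([Z,\bar Z])$ be the scalar Levi form, and let $\lambda_1(\xi)\le\dots\le\lambda_m(\xi)$ be its eigenvalues. We call $M$ \emph{uniformly $k$-concave} at $p_0$ if, for some $c>0$,
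\begin{equation}\label{conc}
\lambda_k(\xi)\le-c\,|\cL_\xi|
\end{equation}
for all $\xi\in H^0M$ over a neighborhood of $p_0$. Here $\cL_\xi$ is allowed to be zero.

\begin{thm}\label{geom}
Let $k\ge2$, and let $M$ be bracket generating and uniformly $k$-concave at $p_0$. Then:
\begin{enumerate}
\item $M$ is locally embeddable at $p_0$;
\item every germ of $CR$ distribution at $p_0$ extends holomorphically to a full neighborhood of $p_0$ in $\C^n$;
\item every germ at $p_0$ of a smooth $\db_M$-closed $(0,q)$-form, $1\le q<k$, is $\db_M$-exact.
\end{enumerate}
\end{thm}

When the Levi map has constant rank, the hypothesis is pointwise.

\begin{cor}\label{glob}
Let $M$ be bracket generating at all points. Assume that the dimension of $\{\cL_\xi\mid\xi\in H^0_pM\}$ is independent of $p$, and that every \emph{nonzero} scalar Levi form has at least two negative eigenvalues. Then $M$ has a generic $CR$-embedding into a complex manifold, whose germ along $M$ is unique.
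\end{cor}

In the pseudoconvex case the same method does not need a maximal estimate. Say that $M$ is \emph{of finite type} if there is no germ $(S,p)$ of a submanifold of positive dimension whose tangent spaces agree with complex subspaces of $HM$ up to an error flat at $p$. This holds if the D'Angelo type, computed in a formal embedding, is finite at each point.

\begin{thm}\label{five}
Let $m=2$ and $d=1$. If $M$ is pseudoconvex and of finite type, then it is locally embeddable at every point.
\end{thm}

Nacinovich and Porten \cite{NP} showed that, on a locally embeddable $CR$ manifold, hypoellipticity for functions is equivalent to holomorphic extension. Using the estimates of \cite{AHNP}, they applied this to manifolds with highly degenerate Levi forms. Embeddability is a hypothesis there, and regularity in degree zero cannot replace it: for $m\ge2$, the non-embeddable structures of signature $(1,m-1)$ of Jacobowitz and Treves \cite{JT} are $CR$-hypoelliptic. Theorem~\ref{main} shows that maximal regularity one degree higher does replace it. The examples of \cite{JT} also show that $k\ge2$ is needed in Theorem~\ref{geom}. The product of Nirenberg's example \cite{Ni} with $\C$ shows that the type condition cannot be dropped from Theorem~\ref{five}.

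Strictly pseudoconvex manifolds of dimension at least seven were embedded by Kuranishi, Akahori and Webster \cite{Ku,Ak,We}. In dimension five, the homotopy formula used by Webster does not exist \cite{NR}. For $d=1$, Catlin \cite{C2} extended the $CR$ structure to a complex structure on one side when there are three positive Levi eigenvalues. Cho \cite{Cho} treated pseudoconvex manifolds of finite type and of dimension at least seven with at most one degenerate eigenvalue. In higher codimension, \cite{Po,LT,BH} concern perturbations of embedded manifolds that are $2$- or $3$-pseudoconcave. Part (3) of Theorem~\ref{geom} was proved for embedded $k$-pseudoconcave manifolds in \cite{Na}. Pseudoconcavity in that sense forces commutators of length two to span $TM$, whereas Theorem~\ref{geom} allows any length. Other weak concavity conditions are studied in \cite{NP2}.

We follow Catlin's plan of making a formal complexification integrable by a Newton iteration. We replace his boundary value problem by Carleman estimates whose parameter grows during the iteration, so that no estimate for the ambient complex in degree three is needed. The second ingredient is the construction of concave weights at degenerate covectors. We do not know whether a subelliptic estimate would suffice in Theorem~\ref{main}, and we do not claim that \eqref{conc} implies \eqref{max}.

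In \S\ref{s2} we fix notation. The iteration is carried out in \S\ref{s3}. In \S\ref{s4} we study scaling limits and commutators. The three theorems are proved in \S\ref{s5}, \S\ref{s6} and \S\ref{s7}, and \S\ref{s8} contains examples.

\section{Formal complexification}\label{s2}
Choose coordinates $(x,s)\in\R^{2m}\times\R^d$, centered at $p_0$, in which $HM$ and $T^{0,1}M$ are spanned respectively by
\[
X_a=\partial_{x_a}+\sum_lb_{al}\partial_{s_l}\quad(a\le2m),\qquad
Z_j=X_j+\sum_hc_{jh}X_{m+h}\quad(j\le m),
\]
with $b(0)=0$ and $c(0)=i\,\mathrm{Id}$. Involutivity forces $[Z_j,Z_h]=0$. A vector is \emph{vertical} if it annihilates $x$. We identify $\xi\in H^0M$ with its restriction to vertical vectors, that is, with an element of $\R^d$.

Put $w=s+it\in\C^d$, so that $M=\{t=0\}$. From now on \emph{flat} means vanishing to infinite order along $M$, unless a point is specified. Extend $b$ and $c$ so that $\partial_{\bar w}b$ and $\partial_{\bar w}c$ are flat and $b(x,\bar w)=\overline{b(x,w)}$. Extend $X_a$ by
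\begin{equation}\label{Xa}
X_a=\partial_{x_a}+2\re\sum_lb_{al}\partial_{w_l},
\end{equation}
and $Z_j$ by the same formula as before. The fields $Z_j$ and $\partial_{\bar w_l}$ span the $(0,1)$-bundle of an almost complex structure $J_0$, which induces the given $CR$ structure on $M$. Modulo the $\partial_{\bar w_l}$, their commutators have coefficients that are almost analytic in $w$ and vanish on $M$. These coefficients are therefore flat.

Use the complex coordinates $\zeta=(x_1+ix_{m+1},\dots,x_m+ix_{2m},w)$. An almost complex structure close to the standard one has a $(0,1)$-frame $V_j=\partial_{\bar\zeta_j}+\sum_hA_j^h\partial_{\zeta_h}$, where $A$ is a $\C^n$-valued $(0,1)$-form. With the Kodaira--Spencer bracket, set
\[
N(A)=\db A+\tfrac12[A,A],\qquad D_A=\db+[A,\cdot\,].
\]
Integrability means $N(A)=0$, and we have the identities
\begin{equation}\label{dgla}
D_AN(A)=0,\quad D_A^2=[N(A),\cdot\,],\quad N(A+u)=N(A)+D_Au+\tfrac12[u,u].
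\end{equation}
If $A_0$ is the form of $J_0$, then $N(A_0)$ is flat.

The complex Hessian of a real function $f$ is the Hermitian form
\begin{equation}\label{hess}
\Hs f(V)=\bar VVf-[\bar V,V]^{0,1}f
\end{equation}
on $(0,1)$-vectors. For $J_0$ we have $\Hs\langle\xi,t\rangle=\frac12\cL_\xi$ on $T^{0,1}M$.

Besides the Newlander--Nirenberg theorem, we use its boundary version, due to Catlin \cite{C1}: \textsl{an integrable almost complex structure that is smooth up to a smooth pseudoconvex boundary has, near each boundary point, holomorphic coordinates that are smooth up to the boundary.}

\section{Integrability from concave weights}\label{s3}
Let $G$ be either $\{t\ne0\}$ or, when $d=1$, the side $\{t>0\}$.

\begin{dfn}
Let $2\le k<n$. We say that $G$ \emph{carries $k$-concave weights} if the following data exist inside every small ball centered at $0$. There is a smooth function $\varrho>0$ on $G$. For each small $\epsilon>0$ there are an open set $\Omega\subset G\cap\{\varrho<\epsilon\}$, a smooth function $\psi:\Omega\to(-\infty,1)$, and $J_0$-Hermitian metrics $g_1,g_2$ on $\Omega$, with fundamental forms $\omega_1,\omega_2$. They satisfy, with constants independent of $\epsilon$:
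\begin{enumerate}
\item[(W1)] $C^{-1}\varrho^K\le|t|\le C\varrho$ and $\psi\ge\log\varrho$. The sets $\{\psi\le c,\ \varrho\ge c'\}$ are compact for $c<1$, $c'>0$. The set $\{\psi<-1\}$ contains all points of $G$ sufficiently close to $0$.
\item[(W2)] Each $g_i$ dominates $C^{-1}$ times the Euclidean metric. The coefficients of $g_i$, $d\psi$ and $d\log\varrho$ satisfy $|\partial^\alpha f|\le C_\alpha\varrho^{-K(1+|\alpha|)}$ for all $\alpha$.
\item[(W3)] $|d\psi|_{g_1}$, $|d\log\varrho|_{g_2}$ and $|d\omega_i|_{g_i}$ are at most $C$.
\item[(W4)] For $0<\alpha\le1$, the sum of any $n-k$ eigenvalues of $\Hs(\psi+\alpha\log\varrho)$, relative to $g_1+\alpha g_2$, is at most $-1$.
\end{enumerate}
\end{dfn}

By averaging, (W4) also holds for sums of $n-q$ eigenvalues when $q\le k$.

\begin{thm}\label{int}
Assume that $G$ carries $k$-concave weights.
\begin{enumerate}
\item[(a)] Near $0$ there is an integrable structure $J$, smooth on $\overline G$, such that $J-J_0$ is flat.
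\item[(b)] For this $J$, every germ on $\overline G$ of a flat $\db$-closed $(0,q)$-form, $1\le q\le k$, is $\db$ of a flat germ.
\end{enumerate}
\end{thm}

We first outline the proof. The tensor $N$ is measured on $\{\psi<c\}$ with the weight $e^{\tau(c-\psi)}$. One linear elliptic equation gives a correction after which $N$ is closed and coclosed, up to quadratic terms. A Carleman estimate then lets us increase $\tau$ by $\tau^{1/3}$, at a cost polynomial in $\tau$. Lowering $c$ by a multiple of $\tau^{-5/6}$ gains a power of $e^{-\tau^{1/6}}$, which outweighs this cost. The total decrease of $c$ is finite.

\subsection{Norms}
Below, $K$ denotes exponents that depend only on $n$ and on the exponents in (W1) and (W2). Finitely many occur, and $K_*$ is larger than all of them. We choose $\sigma_0\gg K_*^2$, then $\tau_0\gg\sigma_0$, and finally $\epsilon$ small. The constants $C$ and $C_j$ do not depend on these three choices.

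A \emph{state} is a quadruple $(\mu,\sigma,\tau,c)$. Here $\mu$ is a smooth $\C^n$-valued $(0,1)$-form with compact support in $\Omega$, and $\sigma_0\le\sigma\le\tau$, $\tau\ge\tau_0$, $-1\le c\le0$. For a state we put
\[
N=N(A_0+\mu),\quad D=D_{A_0+\mu},\quad\Omega_c=\{\psi<c\},\quad W=e^{\tau(c-\psi)},\quad g=g_1+\tfrac\sigma\tau g_2 .
\]
Note that $W\ge1$ on $\Omega_c$ and that $N$ is flat. By (W3),
\begin{equation}\label{grad}
|d\psi|_g\le C,\qquad|d\log\varrho|_g^2+|d\omega_g|_g^2\le C\tau/\sigma .
\end{equation}
Forms are measured with the matrix of $g$ in the $(0,1)$-frame of $J_0$, and with the Euclidean norm on their values. Set
\[
\|v\|^2=\int_{\Omega_c}|v|_g^2\,W^2\varrho^{-2\sigma}\,dV_g .
\]
Let $D^*$ be the formal adjoint for this norm, and write
\[
\cD v=(D^*v,Dv),\qquad T(u,u')=Du+D^*u' .
\]
Thus $T$ is the adjoint of $\cD$.

For $p\in\Omega_c$, let $B_p$ be the ellipsoid with center $p$ and radius $\varrho(p)^K/\tau$ in the constant metric $g(p)$. For suitable $K$, (W1) and (W2) give $B_p\subset\Omega$ and show that $\psi$ and $\log\varrho$ oscillate by $O(1/\tau)$ on $B_p$. Hence the weights are comparable to constants there. Map the unit ball affinely onto $B_p$, and let $[v]_j(p)$ be the $\cC^{j,1/2}$ norm of the pulled back coefficients of $v$. The ellipsoids shrink, and $[v]_j$ decreases, when $\sigma$ or $\tau$ increases. For $j\ge2$ and $\nu\in\{\sigma,\sigma+1\}$, define
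\begin{gather*}
E_{j,\nu}=\|\varrho^{\sigma-\nu}N\|+\sup_{\Omega_c}W\varrho^{K_*-\nu}[N]_j,\qquad
Y_j=\sup_{\Omega_c}\varrho^{-K_*}[\mu]_{j+1},\\
F_{j,\nu}=E_{j,\nu}+Y_jE_{2,\nu}.
\end{gather*}
All these quantities are finite. The state is \emph{admissible} if
\[
E_{2,\sigma}\le1,\qquad Y_2\le1,\qquad|\nabla\mu|\le\varrho^{K_*}\ \text{ on }\Omega_c .
\]

\subsection{The Carleman estimate}
\begin{lem}\label{carl}
In an admissible state, $\tau\|v\|^2\le C\|\cD v\|^2$ for all $(0,q)$-forms $v\in\cC_0^\infty(\Omega_c)$ with $q\le k$.
\end{lem}

\begin{proof}
Give the structure $A_0+\mu$ the Hermitian metric that has the matrix of $g$ in the frame $V_j$. Since $|\mu|+|\nabla\mu|\le2\varrho^{K_*}$, the bounds \eqref{grad} persist, and (W4) persists with $-\frac12$ in place of $-1$.

Identify $d\bar\zeta_j$ with the $(0,1)$-coframe dual to $V_j$. Then $D$ and $D^*$ differ by bounded operators of order zero from the operators $\db$ and $\db^*$ of this almost Hermitian manifold, acting on each component. So we may take $v$ scalar.

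Write the weight as $e^{-2\varphi}$, with $\varphi=\tau(\psi-c)+\sigma\log\varrho$, and put $\partial_\varphi=e^{2\varphi}\partial e^{-2\varphi}$. Let $\Lambda$ be contraction with the fundamental form $\omega$, and let $\mathsf t=|d\omega|+|N|$. The torsion of the Chern connection is $O(\mathsf t)$. Therefore the K\"ahler identities hold up to terms of order zero:
\begin{gather*}
[\Lambda,\partial_\varphi]=i\db^*+O(\mathsf t),\qquad[\Lambda,\db]=-i\partial_\varphi^*+O(\mathsf t),\\
\partial_\varphi\db+\db\partial_\varphi=2\,\partial\db\varphi\wedge{}+O(\mathsf t^2).
\end{gather*}
Apply $-i\Lambda$ to the last identity, evaluate on $v$, and pair with $v$. As $\Lambda v=\Lambda\db v=0$, we get
\[
-2\big(\Lambda(i\partial\db\varphi\wedge v),v\big)\le2\|\db v\|^2+2\|\db^*v\|^2+C\|\mathsf tv\|^2 .
\]
In a frame that diagonalizes $\Hs\varphi$, the operator $\Lambda(i\partial\db\varphi\wedge\cdot)$ multiplies the component $v_I$ by the sum of the $n-q$ eigenvalues whose index is not in $I$. So the left side is at least $\tau\|v\|^2$. Since $\mathsf t^2\le C\tau/\sigma$, the last term can be absorbed.
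\end{proof}

Let $S$ be obtained from $\cD$ by deleting the terms of order zero that contain derivatives of $\mu$. Then $S-\cD$ is bounded. Consider the additional weights
\[
\theta=\theta_1(c-\psi)-\theta_2\log\varrho,\qquad0\le\theta_1\le\tau^{1/3},\quad0\le\theta_2\le5K_*,
\]
and put $\|v\|_\theta=\|e^\theta v\|$. By \eqref{grad}, $|d\theta|_g$ is an arbitrarily small multiple of $\sqrt\tau$. Hence $e^\theta Se^{-\theta}$ and $e^{\pm\theta}\cD e^{\mp\theta}$ differ from $\cD$ by terms that Lemma~\ref{carl} absorbs. For $v$ as in that lemma, we obtain
\begin{equation}\label{coer}
\tau\|v\|_\theta^2+\|Sv\|_\theta^2\le C\|\cD v\|_\theta^2\le C'\re(TSv,v)_\theta .
\end{equation}

\subsection{One step}
Set $\delta=\tau^{-5/6}$, $\tau_+=\tau+\tau^{1/3}$ and $c_+=c-4\delta$.

\begin{lem}\label{step}
Take an admissible state with $c_+\ge-1$, and an integer $j_0\ge2$. There is $u\in\cC_0^\infty(\Omega)$ such that the state $(\mu+u,\sigma,\tau_+,c_+)$ satisfies
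\begin{equation}\label{rec}
E^+_{j,\nu}+\sup_{\Omega_{c_+}}\varrho^{2K_*-\nu}[u]_{j+1}\le C_j\,e^{-\tau^{1/6}}F_{j,\nu}
\end{equation}
for $2\le j\le j_0$ and $\nu\in\{\sigma,\sigma+1\}$. The constants do not depend on $j_0$.
\end{lem}

\begin{proof}
We may assume $N\not\equiv0$ on $\Omega_c$.

\emph{The linear equation.}
Complete the compactly supported $(0,2)$-forms in the norm $\|\cD v\|_\theta$, with the largest allowed $\theta$. By \eqref{coer} and the Lax--Milgram theorem, this space contains a solution of $TS\beta=-N$, which is smooth by ellipticity. The solution also lies in the completions for all smaller $\theta$. Put $U=(u,u')=S\beta$. Then \eqref{coer} gives
\begin{equation}\label{L2}
\|\beta\|_\theta+\|U\|_\theta\le C\|N\|_\theta\qquad\text{for every allowed }\theta .
\end{equation}
Let $\gamma=N+Du=-D^*u'$. By \eqref{dgla},
\begin{equation}\label{gam}
N(A_0+\mu+u)=\gamma+\tfrac12[u,u],\qquad D\gamma=[N,u],\qquad D^*\gamma=-[N,\cdot\,]^*u' .
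\end{equation}

\emph{Local estimates.}
Rescale $B_p$ to the unit ball, and use constant frames that are orthonormal at $p$. This changes the norms by factors at most $(\tau/\varrho)^K$, with $K$ independent of $j$. After multiplication by the radius of $B_p$, the operators $\cD$ and $T$ have coefficients bounded in $\cC^{j,1/2}$ by $C_j(1+Y_j)$. The coefficients of $S$ satisfy this bound in $\cC^{j+1,1/2}$; this is the reason for introducing $S$.

Both $TS$ and $T\cD$ have a scalar, uniformly elliptic principal part. For such a system $P$, with coefficients bounded in $\cC^{0,1/2}$, Schauder's estimate and interpolation give
\begin{equation}\label{sch}
\|v\|_{\cC^{i+2,1/2}}\le C_i\Big(\|Pv\|_{\cC^{i,1/2}}+(1+\|P\|_{\cC^{i,1/2}})\big(\|Pv\|_{\cC^{0,1/2}}+\|v\|_{L^2}\big)\Big).
\end{equation}
The norm on the left is taken on the half ball. We recover $B_p$ by covering it with half ellipsoids centered at nearby points. This moves $\psi$ by $O(1/\tau)$, which is much less than $\delta$.

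Applying \eqref{sch} to $\beta$, and using \eqref{L2}, we find
\begin{equation}\label{U}
[U]_{j+1}\le C_j\tau^KF_{j,\nu}\,W^{-1}\varrho^{\nu-2K_*}\qquad\text{on }\Omega_{c-\delta}.
\end{equation}
The expressions $\cD\gamma$ and $[u,u]$ are bilinear in $N$ and $U$, and contain at most one derivative. Estimate one factor with the indices $(j,\nu)$, and the other with $(2,\sigma)$, for which $F_{2,\sigma}\le2$. Since $\sigma\ge6K_*$, this gives
\begin{equation}\label{quad}
[\cD\gamma]_{j-1}+\big[[u,u]\big]_j\le C_j\tau^KF_{j,\nu}\,W^{-2}\varrho^{\nu+K_*}\qquad\text{on }\Omega_{c-\delta}.
\end{equation}

Put $W_+=e^{\tau_+(c-\psi)}\le W^2$. As $N$ is flat, \eqref{L2} for the largest $\theta$ also gives
\begin{equation}\label{qual}
[U]_j=O(W_+^{-1}\varrho^{\sigma+4K_*})\qquad\text{on }\Omega_{c-\delta}
\end{equation}
for each $j$, with a constant that we do not control. Let $\eta$ be a cutoff function of $\varrho/\epsilon'$ that vanishes for $\varrho<\epsilon'$ and equals $1$ for $\varrho>2\epsilon'$. By (W1) and \eqref{qual}, we may insert $\eta$ and let $\epsilon'\to0$. This justifies the integrations by parts below.

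\emph{Increasing the weight.}
Let $\chi$ be a cutoff function of $\psi$, supported in $\Omega_{c-\delta}$ and equal to $1$ on $\Omega_{c-2\delta}$, with $|d\chi|_g\le C/\delta$. Take $\theta=(\sigma-\nu)\log\varrho$. From $\gamma=N+Du$ we get
\[
\|\chi\gamma\|_\theta^2\le\|\chi\gamma\|_\theta\big(\|N\|_\theta+C\tau\|u\|_\theta\big)+\|\chi D^*\gamma\|_\theta\|u\|_\theta .
\]
By \eqref{L2} and \eqref{quad}, it follows that $\|\chi\gamma\|_\theta\le C\tau^KF_{2,\nu}$.

Next take $\theta'=\theta+\tau^{1/3}(c-\psi)$, and a similar cutoff $\chi'$, supported in $\Omega_{c-2\delta}$ and equal to $1$ on $\Omega_{c-3\delta}$. On the support of $d\chi'$ we have $\theta'-\theta\le3\delta\tau^{1/3}\le3$. So \eqref{coer} and \eqref{quad} give
\[
\|\chi'\gamma\|_{\theta'}\le C\|\chi'\cD\gamma\|_{\theta'}+C\delta^{-1}\|\chi\gamma\|_\theta\le C\tau^KF_{2,\nu}.
\]
Now apply \eqref{sch} to $\gamma$, with $P=T\cD$ and $i=j-2$. With \eqref{quad}, this yields
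\[
W_+\varrho^{K_*-\nu}[\gamma]_j\le C_j\tau^KF_{j,\nu}\qquad\text{on }\Omega_{c_+}.
\]
By \eqref{quad}, the term $[u,u]$ satisfies the same two bounds as $\gamma$.

The weight of the new state is $e^{-4\delta\tau_+}W_+$, and its metric is within a factor $2$ of $g$. Also $W\ge e^{4\delta\tau}$ on $\Omega_{c_+}$. As $\delta\tau=\tau^{1/6}$, these bounds and \eqref{U} give \eqref{rec}.

Finally, replace $u$ by $\eta\chi u$, which has compact support. By \eqref{qual}, the resulting changes in the finitely many norms in \eqref{rec} tend to $0$ with $\epsilon'$.
\end{proof}

\subsection{Proof of Theorem~\ref{int}}
Start with the state $(0,\sigma_0,\tau_0,0)$. It is admissible for small $\epsilon$, by (W1) and the flatness of $N(A_0)$. At step $i$, apply Lemma~\ref{step} with $j_0=i+2$, obtaining a correction $u_i$. Then replace $\sigma$ by $\sigma+1$ if the state so obtained has $E_{j,\sigma+1}\le1$ for all $2\le j\le\sigma$. Such a replacement changes $g$ by at most a factor $2$.

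Put $\vartheta_i=\exp(-\tau_i^{1/6})$. Since $\tau_{i+1}-\tau_i=\tau_i^{1/3}$, we have
\[
\sum_i\tau_i^{-5/6}=\sum_i(\tau_{i+1}-\tau_i)\,\tau_i^{-7/6}\le C\tau_0^{-1/6}.
\]
So $c$ stays above $-1$. For each $L$, the sum $\sum\tau_i^L\vartheta_i$ is finite, and it is small when $\tau_0$ is large. Now \eqref{rec} with $(j,\nu)=(2,\sigma)$ shows inductively that all the states are admissible. It also shows that $N\to0$ on $\Omega_{-1}$.

We claim that $\sigma\to\infty$. Otherwise $\sigma$ is eventually constant; let $\nu=\sigma+1$. By \eqref{rec}, $E_{2,\nu}$ stays bounded. For fixed $j$ and large $i$, step $i$ then multiplies $E_{j,\nu}+Y_j$ by at most $1+C\vartheta_i$. So this quantity stays bounded, and \eqref{rec} gives $E_{j,\nu}\to0$. But then $\sigma$ is raised, a contradiction.

Fix $j$. For large $i$, step $i$ multiplies $\max(1,E_{j,\sigma},Y_j)$ by at most $1+2C_j\vartheta_i$, and raising $\sigma$ does not increase this maximum. Thus it stays bounded, and for large $i$
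\[
[u_i]_{j+1}\le C'_j\,\vartheta_i\,\varrho^{\sigma_i-2K_*}\qquad\text{on }\Omega_{-1}.
\]
Passing to Euclidean derivatives of order at most $j$ costs a factor $(\tau_i/\varrho)^{Kj}$. Each $u_i$ vanishes near $M$, and $\sigma_i\to\infty$. Hence $\mu=\sum u_i$ converges with all derivatives on $\Omega_{-1}$, is flat, and satisfies $N(A_0+\mu)=0$. This proves (a).

For (b), let $f$ be flat and closed, and take the weights in a ball where $f$ and $J$ are defined. As $J-J_0$ is flat, Lemma~\ref{carl} holds for the fixed operator $D=\db_J$ on scalar forms when $\epsilon$ is small. Repeat the iteration with $\mu$ a scalar $(0,q-1)$-form, $N=f+\db_J\mu$, $S=\cD$ and $Y_j=0$. The bilinear terms in \eqref{gam} are now absent. The limit is a flat solution of $\db_J\mu=-f$. \qed

\section{Scaling limits and commutators}\label{s4}
Assume that $M$ is bracket generating at $0$. For a word $I=(a_1,\dots,a_j)$, put $|I|=j$ and $X_I=[X_{a_1},[\dots,X_{a_j}]]$, using the extensions \eqref{Xa}. For $|I|\ge2$ these fields are vertical and almost holomorphic on the fibers $\{x=\text{const}\}$. Fix $\kappa$ such that those with $2\le|I|\le\kappa$ span the vertical tangent space of $M$ near $0$. For $\xi\in H^0M$ we write
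\[
\ell^{(j)}(\xi)=\big(\xi(X_I)\big)_{|I|=j}.
\]
Note that $|\ell^{(2)}(\xi)|$ is comparable to $|\cL_\xi|$.

We use the scaling theorem of Nagel, Stein and Wainger \cite{NSW}, in the single scale form of \cite{St,SS}. \textsl{Let $Y_1,\dots,Y_r$ be real vector fields that span the tangent space and have bounded Euclidean derivatives. Assume that their Carnot--Carath\'eodory unit ball at $p$ is relatively compact. Assume also that $[Y_i,Y_j]=\sum c_{ij}^lY_l$ on this ball, with bounds for the $c_{ij}^l$ and for all their iterated $Y$-derivatives. Choose among the $Y_i$ a basis whose determinant at $p$ is at least a fixed fraction of the largest one. Then the exponential map of this basis at $p$ is a diffeomorphism on a ball, where the pullbacks of the $Y_i$ are bounded in $\cC^\infty$ and span uniformly. The radius and the bounds depend only on the given bounds.}

For $p\in M$ and small $\delta>0$, apply this to the fields
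\begin{equation}\label{fam}
\delta X_a,\qquad\delta^{|I|}X_I,\qquad\delta^{|I|}J_0X_I\qquad(2\le|I|\le\kappa).
\end{equation}
The structure equations follow from the Jacobi identity. Commutators of length greater than $\kappa$ contribute coefficients $O(\delta)$. The flat errors contribute $O(\delta^\infty)$, because $|t|\le C\delta$ on the unit ball. As a basis, take the $\delta X_a$ and $d$ pairs $\delta^{|I|}X_I$, $\delta^{|I|}J_0X_I$ of maximal determinant.

We obtain charts $\Phi_{p,\delta}$, defined on a fixed ball of $\R^{2m}\times\C^d$. They cover the map $x\mapsto x(p)+\delta x$ and commute with $w\mapsto\bar w$. Their derivatives are bounded, and $|d\Phi_{p,\delta}^{-1}|\le C\delta^{-\kappa}$. They are holomorphic on the fibers up to $O(\delta^\infty)$, since the equations of the flow are.

A \emph{model} is a $\cC^\infty$ limit, as $\delta\to0$ and $p$ varies in a small compact neighborhood of $0$, of the pullbacks of $\delta X_a$ and $J_0$. Every sequence with $\delta\to0$ has a subsequence converging to a model, and the models form a compact set. A model has the form \eqref{Xa}, with $b$ holomorphic in $w$ and with \emph{constant} $c_{jh}$. Its commutators of length at most $\kappa$ span, and the longer ones vanish. Rescaling only multiplies Levi forms by $\delta^2$, so the models inherit inequalities such as \eqref{conc}.

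The next lemma shows that a degenerate Levi form moves in sufficiently many complex directions. It applies to $M$ and to its models.

\begin{lem}\label{gen}
Let $M$ be bracket generating near $p$. Assume that
\begin{equation}\label{restr}
|\cL_\xi|\le C\,\big|\cL_\xi|_{V}\big|
\end{equation}
for all $\xi$ over a neighborhood of $p$ and all subspaces $V\subset T^{0,1}M$ of a given dimension. Let $\xi\in H^0_pM$ and $j\ge2$ satisfy
\[
\ell^{(2)}(\xi)=\dots=\ell^{(j)}(\xi)=0,\qquad\ell^{(j+1)}(\xi)\ne0 .
\]
Then every $V\subset T_p^{0,1}M$ of that dimension contains a vector $\sum z_aX_a$ such that $\sum z_a\,\xi([X_a,X_I])\ne0$ for some $I$ with $|I|=j$.
\end{lem}

\begin{proof}
Suppose that $V$ contains no such vector. Pass to a model at the fixed point $p$. The covectors $\delta^{-j-1}\Phi_{p,\delta}^*\xi$ converge to a covector $\xi'\ne0$. It agrees with $\xi$ on the commutators of length $j+1$ and annihilates all the others.

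We now work in the real points of the model. Let $V_\R$ be the space of real parts of vectors of $V$, regarded as constant combinations of the $X_a$. Let $\mathfrak h$ be the Lie algebra generated by $V_\R$, and let $O$ be its local orbit through $0$. As $\mathfrak h$ is finite dimensional, $T_qO=\mathfrak h(q)$ for $q\in O$. The vertical part of this space is $[\mathfrak h,\mathfrak h](q)$. By assumption, $\xi'$ annihilates $[\mathfrak h,\mathfrak h](0)$. So we reach a contradiction if we show that every $X_I$ with $|I|\ge2$ is tangent to $O$.

We use induction on $i=|I|\ge2$. Let $q\in O$, and let $\eta\in H^0_q$ annihilate $[\mathfrak h,\mathfrak h](q)$. The flows of the $X_a$ preserve the fibration. So we can transport $\eta$ by a composition of the flows of $X_{a_1},\dots,X_{a_{i-2}}$, with times $y=(y_1,\dots,y_{i-2})$. Call the result $\eta_y$.

The Taylor coefficients of order $e$ of $\eta_y([X,X'])$ are multiples of the values of $\eta$ on $e$-fold commutators of the $X_a$ with $[X,X']$. Suppose that $X,X'\in V_\R$ and $e\le i-2$. By the Leibniz rule, such a commutator is a sum of brackets of two fields. Each of the two lies in $V_\R$ or is a combination of commutators of length between $2$ and $i-1$. By induction both are tangent to $O$, and hence so is their bracket.

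Therefore $\cL_{\eta_y}|_V=O(|y|^{i-1})$. By \eqref{restr}, $\eta_y([X_a,X_{a'}])=O(|y|^{i-1})$ for all $a,a'$. The coefficient of $y_1\cdots y_{i-2}$ in this expression is $\pm\eta(X_I)$, where $I$ can be any word of length $i$. Thus $\eta(X_I)=0$ for every such $\eta$, and $X_I$ is tangent to $O$.
\end{proof}

\section{Proof of Theorem~\ref{geom}}\label{s5}
\begin{prop}\label{wts}
Let $M$ be bracket generating at $0$, and let $k\ge2$. If \eqref{conc} holds near $0$ for all $\xi$, then $\{t\ne0\}$ carries $k$-concave weights. If $d=1$ and \eqref{conc} holds for $\xi>0$, then $\{t>0\}$ does.
\end{prop}

The level sets of $\varrho$ will be anisotropic tubes around $M$. Their support function is a norm on $H^0M$, which we choose so that its Hessian takes over where the Levi form vanishes.

\begin{proof}
In the one-sided case, only covectors pointing into $G$ are considered below. In both cases \eqref{restr} holds for subspaces of codimension $k-1$.

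Parallel transport along the rays of $\R^{2m}$ gives coordinates in each model, real and holomorphic on the fibers, in which $\sum x_ab_{al}=0$. At $x=0$ we then have $b=0$, and $\partial_{x_a}b_{a'l}$ is antisymmetric in $a,a'$. In particular $\partial_{x_a}(\xi(X_I))=\xi([X_a,X_I])$ there, for constant $\xi$. Moreover, \eqref{hess} gives, for $V=Z+\sum v_l\partial_{\bar w_l}$ at $x=0$,
\begin{equation}\label{gauge}
\Hs f(V)=\nabla^2f(V)+\tfrac12\cL_{\partial_tf}(Z)+O\big(|t||\partial_sf|+|t|^2|\partial_tf|\big)|Z|^2 .
\end{equation}
Here $\nabla^2$ is the real Hessian in these coordinates, extended to a Hermitian form.

\emph{Step 1. The norm.}
Let $V\subset T^{0,1}$ have codimension $k-1$, and let $\Pi_V$ be the orthogonal projection onto $V$. By \eqref{conc}, the form $\cL_\xi|_V$ has an eigenvalue at most $-c|\cL_\xi|$. Hence there are fixed $c_1,c_2>0$ such that, for each $\xi$ and $V$, some Hermitian $P$ satisfies
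\begin{equation}\label{P}
c_1\Pi_V\le P\le\Pi_V,\qquad\tr(P\cL_\xi)\le-c_2|\cL_\xi| .
\end{equation}
Let $\cK$ be the compact set of triples consisting of a model, a unit covector $\xi$ at its origin, and a $P$ with $c_1\Pi_V\le P\le\Pi_V$ for some such $V$. Let $\cK_j\subset\cK$ be defined by $\ell^{(2)}=\dots=\ell^{(j)}=0$. Thus $\cK_\kappa=\emptyset$.

For positive constants $e_2,\dots,e_\kappa$, with $e_\kappa=1$, and a real variable $\lambda$, set
\[
h_j=\Big(\sum_{i=j}^\kappa e_i\,e^{2i\lambda}\,|\ell^{(i)}(\xi)|^2\Big)^{1/2},\qquad
B_j(Z)=\nabla_x^2h_j(Z)-\frac{|Z\partial_\lambda h_j|^2}{\partial_\lambda^2h_j}.
\]
The form $B_j$ is evaluated at the origin and at $\lambda=0$. Where $h_j>0$, we have $\partial_\lambda h_j\ge2h_j$ and, by logarithmic convexity, $\partial_\lambda^2h_j\ge4h_j$. On $\cK_j$, for $j<\kappa$, we have $h_{j+1}>0$ and
\[
B_j(Z)=B_{j+1}(Z)+e_j\,|Z\ell^{(j)}|^2/h_{j+1}.
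\]

We choose $e_{\kappa-1},\dots,e_2$ in this order, so that $\tr(PB_j)>0$ on $\cK_j$. This is vacuous for $j=\kappa$. Suppose that $\tr(PB_{j+1})>0$ on $\cK_{j+1}$. The trace against $P$ of $|Z\ell^{(j)}|^2$ is nonnegative, and by Lemma~\ref{gen} it is positive on $\cK_j\setminus\cK_{j+1}$. By compactness, any large $e_j$ will do.

Put $h=h_2$, which is a norm in $\xi$, and $B=B_2$. By compactness again, for all small $r_0>0$,
\[
\tr(PB)+\frac{c_2}{2r_0}|\cL_\xi|\ge c_3>0\qquad\text{on }\cK,
\]
with $c_3$ independent of $r_0$. By \eqref{P} and the minimax principle, $B-\cL_\xi/2r_0$ has $k$ eigenvalues bounded below by a positive constant. The form $B$ is the Schur complement of $\partial_\lambda^2h$ in $\nabla^2_{x,\lambda}h$. Consequently the form
\begin{equation}\label{form}
(Z,\dot\lambda)\longmapsto\nabla^2_{x,\lambda}h(Z,\dot\lambda)-\frac1{2r_0}\cL_\xi(Z)
\end{equation}
on $T^{0,1}\oplus\C$ has $k+1$ eigenvalues bounded below by a positive constant independent of $r_0$.

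\emph{Step 2. The tubes.}
On the fibers $\{x=\text{const}\}$ of the ambient space, let $\gamma_\delta$ be the Riemannian metric whose dual is
\[
\sum_{2\le|I|\le\kappa}e_{|I|}\,\delta^{2|I|}\,\big(X_I\otimes X_I+J_0X_I\otimes J_0X_I\big).
\]
Let $r(q,\delta)$ be the $\gamma_\delta$-distance from $q$ to $M$ within its fiber. For $\lambda>0$,
\[
e^{-\kappa\lambda}r(q,\delta)\le r(q,e^\lambda\delta)\le e^{-2\lambda}r(q,\delta).
\]
Also $C^{-1}|t|\delta^{-2}\le r\le C|t|\delta^{-\kappa}$. So the equation $r(q,\varrho)=r_0$ defines a function $\varrho>0$ on $G$ near $0$. For fixed $r_0$, it satisfies $C^{-1}\varrho^\kappa\le|t|\le C\varrho^2$.

Given $q$, let $\delta=\varrho(q)$, let $p\in M$ be the nearest point in the fiber, and use the chart $\Phi_{p,\delta}$. There the metrics $\gamma_{e^\lambda\delta}$, $|\lambda|\le1$, are uniformly smooth and uniformly positive. Hence $r^2$ is uniformly smooth in a fixed tubular neighborhood of $M$. For small $r_0$, the implicit function theorem shows that $\log(\varrho/\delta)$ is bounded in $\cC^\infty$ on a ball of fixed radius around $q$. It converges there to the corresponding function $f$ of a model whenever the charts converge.

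\emph{Step 3. The Hessian.}
We compute $\Hs f$ in a model, as $r_0\to0$. Let $h^*(x,s,\cdot,\lambda)$ be the norm dual to $h$. Since $w\mapsto\bar w$ is an isometry, $r^2$ is even in $t$, and $r^2=h^*(x,s,t,\lambda)^2+O(|t|^4)$. Put $t=r_0y$, and define $u(x,s,y)$ by $h^*(x,s,y,u)=1$. Then $f=u+O(r_0^2)$, with all derivatives in $(x,s,y)$.

At the point considered, $x=0$, while $s$ and $u$ are $O(r_0^2)$. Up to the error below, we may take $s=u=0$. For $V=Z+r_0\sum v_l\partial_{\bar w_l}$, formula \eqref{gauge} gives
\begin{equation}\label{Hf}
\Hs f(V)=\frac1{2r_0}\cL_{\partial_yu}(Z)+\nabla^2_{x,y}u\big(Z,\tfrac i2v\big)+O(r_0)\,|(Z,v)|^2 .
\end{equation}

Keep $s=0$, and choose the unit covector $\xi$ with $y=\partial_\xi h(0,\xi,0)$. With this $\xi$ fixed, the function
\[
(x,y)\longmapsto h\big(x,\xi,u(x,y)\big)-\langle\xi,y\rangle
\]
is nonnegative. It vanishes on the submanifold parametrized by $(x,\lambda)\mapsto(x,\partial_\xi h(x,\xi,\lambda))$, on which $u=\lambda$. Its differential vanishes there, which gives $\partial_yu=\xi/\partial_\lambda h$. Its Hessian vanishes on vectors tangent to the submanifold, which gives $\nabla^2_{x,y}u=-\nabla^2_{x,\lambda}h/\partial_\lambda h$ on those vectors.

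For each $(Z,\dot\lambda)\in T^{0,1}\oplus\C$, choose $v$ so that $(Z,\frac i2v)$ is the corresponding complex tangent vector. On these vectors, \eqref{Hf} equals the form \eqref{form} multiplied by $-1/\partial_\lambda h$, up to $O(r_0)$. We now fix $r_0$ small. Then $\Hs f$ has $k+1$ uniformly negative eigenvalues in every model. By compactness, the same is true of $\Hs\log\varrho$ in the charts of Step 2, once $\varrho$ is small.

\emph{Step 4. The weights.}
Let $g_0$ be the Hermitian metric for which the $\varrho Z_j$ are orthonormal and orthogonal to the fibers, and which equals $\gamma_\varrho$ on the fibers. It is uniformly smooth and uniformly positive in the charts. Let $\mathsf H$ be the endomorphism that represents $\Hs\log\varrho$ relative to $g_0$. It has $k+1$ eigenvalues at most $-c_4$, for some $c_4>0$.

As in \cite{AV}, we stretch the metric in the remaining directions. Take a smooth $\Theta>0$ on $\R$, with $\Theta(\lambda)=c_4/3$ for $\lambda\le-c_4$ and $\Theta(\lambda)\ge n\lambda$ for all $\lambda$. Put $g_1=g_2=g_0(\Theta(\mathsf H)\cdot,\cdot)$. Relative to this metric, $k+1$ eigenvalues of $\Hs\log\varrho$ are at most $-3$, and all are at most $1/n$. So the sum of any $n-k$ of them is at most $-2$.

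For small $r_1$ and large $\Lambda$, set
\[
\chi=r_1^2-|x|^2-|s|^2,\qquad\psi=\log\varrho-2\log\chi+\Lambda,\qquad\Omega=G\cap\{\chi>0,\ \psi<1\}.
\]
On $\Omega$ we have $\varrho<e^{1-\Lambda}\chi^2$. In the chart at a point of $\Omega$, the derivatives of $\chi$ are $O(\varrho)$. So the derivatives of $\log\chi$ are $O(e^{-\Lambda})$, and (W4) holds for large $\Lambda$. Condition (W1) is clear, and (W3) follows from the uniform bounds in the charts. These bounds and $|d\Phi_{p,\delta}^{-1}|\le C\delta^{-\kappa}$ give (W2). All constants are independent of $\Lambda$, and $\sup_\Omega\varrho\to0$ as $\Lambda\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{geom}]
Proposition~\ref{wts} and Theorem~\ref{int}(a) give an integrable structure $J$ on a full neighborhood of $0$, inducing the given $CR$ structure on $M$. Holomorphic coordinates for $J$ prove (1).

Let $f$ be a smooth $\db_M$-closed $(0,q)$-form, with $0\le q<k$. Extend its coefficients in the frame $Z_j$ almost analytically, and let the extension $\tilde f$ vanish when contracted with the $\partial_{\bar w_l}$. Then $\db\tilde f$ is flat. By Theorem~\ref{int}(b), $\tilde f-u$ is $\db$-closed near $0$ for some flat $u$. For $q\ge1$, the Dolbeault lemma and restriction to $M$ give (3). For $q=0$, we find that all smooth $CR$ germs extend holomorphically. By \cite[Theorem 4.2]{NP}, this is equivalent to the extension of all germs of $CR$ distributions, which is (2).
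\end{proof}

\begin{proof}[Proof of Corollary~\ref{glob}]
The Levi forms make up a vector bundle over $M$. Compactness of the fibers of its unit sphere bundle gives \eqref{conc} locally, with $k=2$. By Theorem~\ref{geom}, $M$ is locally embeddable and $CR$-hypoelliptic at every point. By \cite[Corollary 1.3]{NP}, such a manifold has a global generic embedding, which is unique up to a biholomorphism between neighborhoods of $M$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{s6}
We begin with a necessary condition of a familiar kind; see \cite{De,GR,HN}.

\begin{lem}\label{nec}
If \eqref{max} holds, there is $c>0$ such that each $\xi$ over a neighborhood of $p_0$ with $\cL_\xi\ne0$ satisfies
\[
\lambda_1(\xi)\ge c|\cL_\xi|,\qquad\text{or}\qquad m\ge2\ \text{ and }\ \lambda_2(\xi)\le-c|\cL_\xi| .
\]
\end{lem}

\begin{proof}
Take coordinates $y$ centered at the base point of $\xi$. Choose an orthonormal frame $Z_j$ that diagonalizes $\cL_\xi$ there, with dual coframe $\theta^j$. Apply \eqref{max} to $e^{-iR^2\langle\xi,y\rangle}v(Ry)\,\theta^1$, where $v\in\cC_0^\infty$, and let $R\to\infty$.

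After rescaling, $R^{-1}Z_j$ converges to an operator $P_j$ whose symbol is a linear form. These operators satisfy $[P_j,P_h]=0$ and $[P_j,P_h^*]=\lambda_j\delta_{jh}$. In the limit we get
\[
\sum_j\big(\|P_jv\|^2+\|P_j^*v\|^2\big)\le C\Big(\|P_1^*v\|^2+\sum_{j\ge2}\|P_jv\|^2\Big).
\]
For $\|v\|=1$, the left side is at least $\sum|\lambda_j|$. A linear symplectic change of variables separates the $P_j$ into harmonic oscillators and, when $\lambda_j=0$, operators with constant coefficients. So the infimum of the right side is $C(\lambda_1^++\sum_{j\ge2}\lambda_j^-)$. The two cases of the lemma correspond to $\lambda_1>0$ and $\lambda_1\le0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Replace $M$ by a small connected neighborhood of $p_0$. If $m=1$, Lemma~\ref{nec} applied to $\pm\xi$ shows that all Levi forms vanish, which contradicts the bracket condition. So $m\ge2$. If no scalar Levi form is definite, then $M$ is uniformly $2$-concave and Theorem~\ref{geom} applies.

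Suppose then that some Levi form at a point $p$ is positive definite. The same is true at all nearby points. At each of them, the space of Levi forms has dimension one. Otherwise its nonzero elements would form a connected set, which the two alternatives of Lemma~\ref{nec} would split into disjoint, nonempty, closed parts.

Thus $[X_a,X_{a'}]=\omega_{aa'}Y$ near $p$, with a single vertical field $Y$ and a form $\omega$ of rank $2m\ge4$. The Jacobi identity gives
\[
\sum_{\text{cyclic}}\omega_{aa'}[X_{a''},Y]\equiv0\pmod Y .
\]
Since $\omega$ has rank at least $4$, it follows that $[X_a,Y]\equiv0$ for all $a$. The bracket condition now forces $d=1$.

Fix $\xi=1$, and let $\Sigma\subset M$ be the closed set where $\cL_\xi=0$. Either alternative of Lemma~\ref{nec} implies \eqref{restr} for hyperplanes. Each point of $\Sigma$ lies in one of the sets
\[
\{\ell^{(2)}=\dots=\ell^{(j)}=0,\ \ell^{(j+1)}\ne0\},\qquad2\le j<\kappa .
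\]
At such a point, Lemma~\ref{gen} shows that the map $Z\mapsto Z\ell^{(j)}$ vanishes on no hyperplane. So two components of $\ell^{(j)}$ have independent differentials. Hence $\Sigma$ is covered by countably many submanifolds of codimension two, and $M\setminus\Sigma$ is connected.

By Lemma~\ref{nec}, definiteness of a given sign is an open and closed condition on $M\setminus\Sigma$. After changing the sign of $s$ if necessary, we therefore have $\lambda_m(\xi)\le-c|\cL_\xi|$ for all $\xi>0$. Proposition~\ref{wts} and Theorem~\ref{int}(a) give an integrable structure on $\{t\ge0\}$ near $0$. Its boundary is pseudoconvex, since $\Hs(-t)\ge0$ on $T^{0,1}M$. Catlin's theorem provides holomorphic coordinates that are smooth up to $M$, and their restrictions embed $M$.
\end{proof}

\section{Pseudoconvex manifolds of dimension five}\label{s7}
Let $M$ be as in Theorem~\ref{five}, with the coordinates chosen so that $\cL=\cL_1\le0$. Let $B$ be a small ambient ball centered at $0$. Let $\mathcal N$ be the compact set of unit vectors of $\ker\cL$ over $M\cap\overline B$.

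The following lemma is an abstract form of Catlin's property $(P)$. The duality argument goes back to Sibony \cite{Si}. The analysis of the support is close to the ideas of \cite{DM,Za}.

\begin{lem}\label{propP}
For every $A>0$ there is a smooth real ambient function $\phi$ with $|\phi|\le1$ on $M\cap\overline B$ and $\Hs\phi>A$ on $\mathcal N$.
\end{lem}

\begin{proof}
If not, the Hahn--Banach theorem gives a probability measure $\mathfrak m$ on $\mathcal N$ such that
\[
\Big|\int\Hs\phi\,d\mathfrak m\Big|\le A\sup_{M\cap\overline B}|\phi|\qquad\text{for all }\phi .
\]
Let $\Sigma\subset M$ be the projection of its support, and let $\mathcal I$ be the ideal of smooth functions vanishing on $\Sigma$. For real $f\in\mathcal I$, take $\phi=\cos(Rf)$ and $\phi=\sin(Rf)$, and let $R\to\infty$. We find
\begin{equation}\label{meas}
Zf=0\ \text{ for }Z\in\operatorname{supp}\mathfrak m,\qquad\int\Hs f\,d\mathfrak m=0 .
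\end{equation}
So for each $p\in\Sigma$, the space $\mathcal V_p$ of vectors in $\ker\cL_p$ that annihilate $\mathcal I$ is nonzero.

We claim that, near some $p\in\Sigma$, there is a subbundle $\mathcal V\subset T^{0,1}M$ with fibers $\mathcal V_q$ at the points $q\in\Sigma$, such that $\mathcal V\oplus\overline{\mathcal V}$ is involutive at these points. If $\mathcal V_p=T_p^{0,1}M$ for all $p\in\Sigma$, take $\mathcal V=T^{0,1}M$. It is involutive in this sense because $\cL=0$ on $\Sigma$.

Otherwise $\dim\mathcal V_p=1$ for some $p$. The spaces $\mathcal V_q$ are cut out by smooth linear forms. So near $p$ they are spanned by a smooth unit section $L$ of $T^{0,1}M$. Both $L$ and $\bar L$ preserve $\mathcal I$. On $\Sigma$ we have $[\bar L,L]=Y-\bar Y$, for a section $Y$ of $T^{0,1}M$. For $f\in\mathcal I$, formula \eqref{hess} gives $\Hs f(L)=-Yf$ on $\Sigma$. Apply \eqref{meas} to the products of $f$ with test functions supported near $p$. It follows that $Yf=0$ on $\Sigma$, so that $Y$ preserves $\mathcal I$.

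Let $\theta$ be the characteristic form with $\theta(\partial_s)=1$, and consider the fields $X$ with $\theta(X)\in\mathcal I$. Since $L$ is null on $\Sigma$, the formula
\[
\theta([L,X])=L\theta(X)-d\theta(L,X)
\]
shows that this class is stable under commutators with $L$. The same holds for $\bar L$. By the Jacobi identity, $\theta([[\bar L,L],\bar Y])\in\mathcal I$. As $\bar Y$ preserves $\mathcal I$, this says that $\cL(Y)=0$ on $\Sigma$. Since $\cL$ is semidefinite, $Y_q\in\mathcal V_q$ for $q\in\Sigma$. The claim follows.

Take a real frame $Y_1,\dots,Y_r$ of $\mathcal V\oplus\overline{\mathcal V}$, and put
\[
F(y)=\exp(y_1Y_1)\cdots\exp(y_rY_r)\,p .
\]
The $Y_i$ preserve $\mathcal I$, so $f\circ F$ is flat at $0$ for every $f\in\mathcal I$. The Taylor expansion of $\partial_{y_i}F$ involves only iterated commutators of the $Y_i$, evaluated at $F(y)$. These commutators lie in the span of the $Y_i$, modulo fields with coefficients in $\mathcal I$. So the tangent spaces of the image of $F$ agree with the real part of $\mathcal V$, up to an error flat at $p$. This contradicts finite type.
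\end{proof}

\begin{proof}[Proof of Theorem~\ref{five}]
We construct $2$-concave weights on $G=\{t>0\}$. For a $(0,1)$-vector $V$, pseudoconvexity gives $\Hs t(V)\le C(t|V|^2+|V||Vt|)$ on $G$. As in \cite{DF}, the function $u=-\log t+C'|\zeta|^2$ then satisfies, near $0$ and for large $C'$,
\[
\Hs u(V)\ge\frac{|Vt|^2}{2t^2}+|V|^2\ge2\eta\,|Vu|^2
\]
with some $0<\eta<1$. Put $\varrho=e^{-\eta u}$, which is comparable to $t^\eta$. Then $\Hs(-\varrho)\ge\frac12\eta\varrho\,\Hs u$.

Let $r_1$ be the radius of $B$. Take $\phi$ from Lemma~\ref{propP}, and set
\[
\Phi=\phi+4-10\,r_1^{-2}(|x|^2+s^2)-A_1t+A_2t^2 .
\]
Choose $A$, $A_1$ and $A_2$ large, in this order. The first choice makes $\Hs\Phi$ positive on $\mathcal N$, and the second makes it positive on $T^{0,1}M$. The third makes it positive definite at all points of $M\cap\overline B$. Also $\Phi(0)\ge3$, and $\Phi\le-5$ on $M\cap\partial B$.

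For large $\Lambda$, put
\[
\psi=\Lambda\varrho-\Phi,\qquad\Omega=G\cap B\cap\{\psi<1\},\qquad g_1=-\Hs\psi,\qquad g_2=-\Hs\log\varrho .
\]
On $\Omega$ we have $\Lambda\varrho\le C$. Hence $\Omega$ is close to $M$ and stays away from $\partial B$, and (W1) and (W2) hold uniformly in $\Lambda$.

The bound on $d\log\varrho$ in (W3) is the inequality for $\Hs u$. For $d\psi$ we have
\[
|V\psi|^2\le C|V|^2+C\Lambda^2\varrho^2|Vu|^2\le Cg_1(V).
\]
Each $\omega_i$ is a constant multiple of $i\partial\db f$, with $f=\psi$ or $f=\log\varrho$. So $d\omega_i$ consists of terms containing $N(A_0)$ or its derivatives as a factor, and it is bounded by flatness and (W2). All the eigenvalues in (W4) equal $-1$, and $n-2=1$.

Theorem~\ref{int}(a) now gives an integrable structure on $\{t\ge0\}$ near $0$. Its boundary is pseudoconvex, and Catlin's theorem embeds $M$.
\end{proof}

\section{Examples}\label{s8}
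Fix $\nu\ge2$. For $z\in\C^2$ and $\eta\in\C^{\nu+1}$, let
\[
F=\sum_{j=0}^\nu z_1^j\,z_2^{\nu-j}\,\bar\eta_j .
\]
The differential of $z\mapsto(z_1^jz_2^{\nu-j})_j$ is injective for $z\ne0$, and it is homogeneous of degree $\nu-1$. So the Levi form of the hypersurface $\im w=\re F$ has two positive and two negative eigenvalues, all comparable to $|z|^{\nu-1}$, and its other eigenvalues are zero. The hypersurface is uniformly $2$-concave, although its Levi form vanishes on $\{z=0\}$. Commutators of length $\nu+1$ are needed there.

An example in higher codimension is given by the equations
\[
\im w_\alpha=\re\partial_z^\alpha F,\qquad\im w'_\alpha=\im\partial_z^\alpha F\qquad(|\alpha|<\nu).
\]
This manifold has $CR$ dimension $\nu+3$ and $CR$ codimension $\nu(\nu+1)$. Its scalar Levi forms are the complex Hessians of the functions $\re\,p(\partial_z)F$, where $p$ is a polynomial of degree less than $\nu$.

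At $z=0$, such a form depends only on the homogeneous part $p'$ of $p$ of degree $\nu-1$. If $p'\ne0$, then $v\mapsto(v\cdot\partial_z)p'(\partial_z)F$ is injective, and the form has two eigenvalues of each sign. A translation in $z$ only replaces $p$ by another polynomial of degree less than $\nu$, so the same holds at every point. The manifold is bracket generating, with commutators of length $\nu+1$ needed everywhere. At every point, some nonzero characteristic covectors have zero Levi form, so it is nowhere pseudoconcave.

Corollary~\ref{glob} depends only on the bracket condition and on the pointwise Levi forms. Hence every smooth abstract bracket generating $CR$ manifold whose Levi forms are, at each point, linearly equivalent to those of this example embeds generically into a complex manifold. By Theorem~\ref{geom}, its $CR$ distributions extend holomorphically, and the Poincar\'e lemma holds on it for $(0,1)$-forms.

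\end{document}
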